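\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\fa{{\mathfrak a}}
\def\fd{{\mathfrak d}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fB{{\mathfrak B}}
\def\fM{{\mathfrak M}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\e{{\mathbf{e}}}
\def\eq{{\mathbf{e}}_q}
\def\SL{{\mathrm{SL}}}
\def\Tr{{\mathrm{Tr}}}
\def\Nm{{\mathrm{Nm}}\,}
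\def\mand{\qquad\mbox{and}\qquad}

\begin{document}

\title[Bilinear forms over long intervals]{Bilinear Forms with Kloosterman and Gauss Sums over Long Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bilinear form with Kloosterman sums modulo $q$, with arbitrary weights on arithmetic progressions of lengths $M\le q^{1-\varepsilon}$ and $N\le q$, has norm $O(N^{1/2}q^{1/2}+q^{1-\delta})$. The first term is optimal. The bound holds for every modulus, uniformly in the progressions and in a twisting character, and extends to every ideal of every number field. The proof is elementary and gives an explicit $\delta>0$. It uses neither the Weil bound nor any sum-product or expansion theorem. We give applications to mixed moments of twisted $L$-series with Dirichlet polynomials of length $q^{1-\varepsilon}$ and to the large sieve for exceptional Maass forms.
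\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

For a positive integer $q$, let $\Z_q=\Z/q\Z$, let $\Z_q^*$ be its unit group, and put $\eq(z)=\exp(2\pi i z/q)$. The Kloosterman sum attached to a Dirichlet character $\psi$ modulo $q$ is
$$
\cK_{q,\psi}(m,n)=\sum_{x\in\Z_q^*}\psi(x)\,\eq\left(mx+nx^{-1}\right).
$$
For the principal character this is the classical sum $\cK_q(m,n)$.

By a \emph{progression of length} $M\le q$ we mean a set $\{am+b:~1\le m\le M\}\subseteq\Z_q$ with $a\in\Z_q^*$ and $b\in\Z_q$. Let $\cI$ and $\cJ$ be progressions of lengths $M$ and $N$, carrying complex weights $\cA=\{\alpha_m\}_{m\in\cI}$ and $\cB=\{\beta_n\}_{n\in\cJ}$, where $\alpha_m=0$ unless $m$ is a unit. We study the bilinear forms
$$
\cS_{q,\psi}(\cA,\cB)=\sum_{m\in\cI}\sum_{n\in\cJ}\alpha_m\beta_n\cK_{q,\psi}(m,n).
$$
The Cauchy inequality and the Parseval identity give
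\begin{equation}
\label{eq:trivial}
|\cS_{q,\psi}(\cA,\cB)|\le \|\cA\|_2\|\cB\|_2\,q .
\end{equation}
Once $MN\ge q$, this is at least as strong as what the Weil bound gives. The question is for which $M$, $N$ and $q$ it can be improved by a power of $q$. Such an improvement at $M=N=q^{1/2}$ is the key to the second moment of twisted $L$-series~\cite{BFKMM,KMS,MQW}, while longer sums arise in the spectral theory of automorphic forms~\cite{BlPa,Pas2}.

A power saving requires $M,N\le q^{1-\varepsilon}$. We show that nothing else is needed: no condition on $q$, on $\psi$ or on the progressions. This remains true when $\Z$ is replaced by the ring of integers of any number field.

As in the work of Shkredov~\cite{Shk} and Pascadi~\cite{Pas2}, we view the bilinear form as a matrix coefficient of a representation of $\SL_2(\Z_q)$. Weights on a progression give a vector which is almost fixed by $q^{\varepsilon/2}$ unipotent matrices $U$. If its matrix coefficient is large at $g$, then by the Cauchy inequality it is large at many of the conjugates $gUg^{-1}$.

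The new step is to iterate this conjugation. The same iteration appears in Shimizu's lemma on discrete groups~\cite{Shim}. It squares the lower left entry and multiplies it by a small integer, so the resulting matrices can be analysed with multiplicative characters and Gauss sums. After boundedly many steps their first columns take nearly $q^2$ values. A matrix coefficient cannot be large so often, by a count of the kind used by Sarnak and Xue~\cite{SaXu} and by Bourgain and Gamburd~\cite{BoGa}.

\subsection{General notation}

We write $\|\cA\|_2=\left(\sum_m|\alpha_m|^2\right)^{1/2}$. The number $\varepsilon\in(0,1)$ is fixed throughout. The constants implied by $\ll$ and $O$, the functions $o(1)$ as $q\to\infty$, and the meaning of ``$q$ is large'' may depend on $\varepsilon$ and on the number field or cusp form under consideration, but on nothing else. We use $\E$ and $\Prob$ for averages and probabilities over finite sets.

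\subsection{Previous results}

For constant weights $\cB$ on an interval and any $q$, Shparlinski~\cite{Shp} proves for the classical sums the bound
$$
\left(\|\cA\|_1\|\cA\|_2\right)^{1/2}\left(N^{1/8}q+N^{1/2}q^{3/4}\right)q^{o(1)},
\qquad \|\cA\|_1=\sum_m|\alpha_m|,
$$
in which $\cA$ may be supported on any subset of $\Z_q^*$.

Now let both sequences be arbitrary. For prime $q$, completion~\cite[Theorem~1.17]{FKM} replaces the factor $q$ in~\eqref{eq:trivial} by
\begin{equation}
\label{eq:PV}
\left(N^{1/2}q^{1/2}+M^{1/2}q^{3/4}\right)q^{o(1)},
\end{equation}
which is of no use for $M\ge q^{1/2}$. Kowalski, Michel and Sawin~\cite{KMS} save $q^{-1/64}$ at $M=N=q^{1/2}$ for prime $q$. Savings for all moduli at this point are due to Mili\'cevi\'c, Qin and Wu~\cite{MQW} and to Pascadi~\cite{Pas2}. Blomer and Pascadi~\cite{BlPa} save $q^{-1/32}$ for all moduli, and their bound is nontrivial for
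$$
q^{13/28+\varepsilon}\le M=N\le q^{7/12-\varepsilon}.
$$

Lengths close to $q$ have so far been reached only through growth theorems in groups. For prime $q$, Shkredov~\cite{Shk} obtains a power saving for lengths up to $q^{1-\varepsilon}$ from the theorem of Helfgott~\cite{Helf}. Zhang~\cite{Zh} has developed a theory of expansion in $\SL_2(\Z_q)$ for all $q$, and in the very recent preprint~\cite[Theorem~1.2]{Ded} it is used to obtain a power saving for the classical sums to any integer modulus.

We therefore do not claim as new the existence of a saving for the classical sums over intervals of integers. Our contributions are:
\begin{itemize}
\item a bound which is uniform in the progressions and in $\psi$, and has the optimal first term of~\eqref{eq:PV};
\item the case of an arbitrary ideal of a number field, which is not covered by~\cite{Zh};
\item a short self-contained proof, with an explicit exponent, which requires no growth theorem.
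\end{itemize}

\section{New results}

\subsection{Bounds of sums of Kloosterman sums}

\begin{theorem}
\label{thm:Z}
There is $\delta>0$, depending only on $\varepsilon$, such that for any $q\ge1$, any character $\psi$ modulo $q$ and any progressions of lengths $M\le q^{1-\varepsilon}$ and $N\le q$, we have
$$
\cS_{q,\psi}(\cA,\cB)\ll\|\cA\|_2\|\cB\|_2\left(N^{1/2}q^{1/2}+q^{1-\delta}\right).
$$
One can take $\delta=\exp(-C\varepsilon^{-2})$ with an absolute constant $C$.
\end{theorem}

We have $\sum_{n\in\Z_q}|\cK_{q,\psi}(m,n)|^2=q\varphi(q)$, so some interval of length $N$ carries at least $N\varphi(q)$ of this sum. Hence the first term is sharp up to the factor $(q/\varphi(q))^{1/2}$, and for $N\ge q^{1-2\delta}$ the theorem gives the true size of the norm. The bound~\eqref{eq:PV} does so only for $M\le Nq^{-1/2}$. Exchanging the roles of $m$ and $n$, we see, already for prime $q$, that there is no power saving over~\eqref{eq:trivial} when $M=q^{1-o(1)}$.

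Now let $F$ be a number field of degree $k$ with ring of integers $\cO$. For $x\in F$, let $\|x\|$ be the largest absolute value of a conjugate of $x$, and put
$$
\fB(H)=\{h\in\cO:~\|h\|^k\le H\}.
$$
For a nonzero ideal $\fq\subseteq\cO$ we write
$$
R=\cO/\fq\mand q=\#R.
$$
We fix a primitive additive character $\e$ of $R$, that is, one for which the functions $x\mapsto\e(\xi x)$, $\xi\in R$, exhaust the additive characters. For a character $\psi$ of $R^*$ we set
$$
\cK_{\fq,\psi}(m,n)=\sum_{x\in R^*}\psi(x)\,\e\left(mx+nx^{-1}\right).
$$
A \emph{box of size} $M\ge1$ is a set $\{am+b:~m\in\fB(M)\}\subseteq R$ with $a\in R^*$ and $b\in R$.

\begin{theorem}
\label{thm:F}
Let $\delta=k^{-1}\exp(-C\varepsilon^{-2})$ with a sufficiently large absolute constant $C$. For any nonzero ideal $\fq$, any character $\psi$ of $R^*$, any boxes $\cI$ and $\cJ$ of sizes $M\le q^{1-\varepsilon}$ and $N$, and any weights, we have
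$$
\sum_{m\in\cI\cap R^*}\sum_{n\in\cJ}\alpha_m\beta_n\cK_{\fq,\psi}(m,n)
\ll\|\cA\|_2\|\cB\|_2\left(N^{1/2}q^{1/2+o(1)}+q^{1-\delta}\right).
$$
\end{theorem}

\subsection{Bounds of sums of Gauss sums}

Let $\Omega_q^*$ be the set of primitive Dirichlet characters modulo $q$, and let
$$
\cG_q(\chi,n)=\sum_{x\in\Z_q^*}\chi(x)\,\eq(nx).
$$
With weights on progressions as before, we consider
$$
\cT_q(\cA,\cB)=\sum_{\chi\in\Omega_q^*}\sum_{m\in\cI}\sum_{n\in\cJ}\alpha_m\beta_n\,\cG_q(\chi,m)\,\cG_q(\chi,n).
$$
The orthogonality of characters gives $|\cT_q(\cA,\cB)|\le\|\cA\|_2\|\cB\|_2\,q^2$.

\begin{theorem}
\label{thm:Gauss}
There is $\delta>0$, depending only on $\varepsilon$, such that for any $q\ge1$ and any progressions of lengths $M,N\le q^{1-\varepsilon}$, we have
$$
\cT_q(\cA,\cB)\ll\|\cA\|_2\|\cB\|_2\,q^{2-\delta}.
$$
\end{theorem}

\subsection{Applications}

Let $f$ be a holomorphic Hecke cusp form for $\SL_2(\Z)$ with normalised eigenvalues $\lambda_f(n)$. Let $L(f\otimes\chi,s)$ be the continuation of $\sum_n\lambda_f(n)\chi(n)n^{-s}$. In the mixed moments of~\cite{BFKMM,Shp} we replace the second $L$-value by an arbitrary Dirichlet polynomial. Thus for $q\not\equiv2\pmod4$ we put
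$$
\fM_f(q;\cA)=\frac1{\#\Omega_q^*}\sum_{\chi\in\Omega_q^*}L(f\otimes\chi,1/2)\sum_{m=1}^M\alpha_m\overline\chi(m).
$$

\begin{theorem}
\label{thm:Moment}
There is $\delta>0$, depending only on $\varepsilon$, such that for any $q\not\equiv2\pmod4$ and $M\le q^{1-\varepsilon}$, we have
$$
\fM_f(q;\cA)=\sum_{\substack{m\le M\\ \gcd(m,q)=1}}\frac{\alpha_m\lambda_f(m)}{m^{1/2}}+O\left(\|\cA\|_2\,q^{-\delta}\right).
$$
\end{theorem}

Next, let $u_j$ run through an orthonormal eigenbasis of the exceptional Maass cusp forms for $\Gamma_0(q)$. These have Laplace eigenvalues $1/4-\vartheta_j^2$ with $\vartheta_j>0$ and Fourier expansions
$$
u_j(x+iy)=y^{1/2}\sum_{n\ne0}\rho_j(n)K_{\vartheta_j}(2\pi|n|y)\exp(2\pi inx).
$$

\begin{theorem}
\label{thm:Sieve}
There is $\delta>0$, depending only on $\varepsilon$, such that for any level $q$, any $1\le N\le q^{1-\varepsilon}$ and any complex numbers $a_n$, we have
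$$
\sum_jX^{2\vartheta_j}\Bigl|\sum_{N<n\le2N}a_n\rho_j(n)\Bigr|^2\ll q^{o(1)}\sum_{N<n\le2N}|a_n|^2
\qquad\text{with}\quad X=\frac{q^{1+\delta}}N .
$$
\end{theorem}

Deshouillers and Iwaniec~\cite[Theorem~5]{DeIw} allow $X=q/N$. The improvement for all levels in~\cite{BlPa} applies when $N\le q^{7/12-\varepsilon}$.

\section{Preliminaries}

\subsection{Residue rings}

We work in $R=\cO/\fq$ and write $\varphi=\#R^*$. A reader interested only in $\Z_q$ may take $k=1$ and $\cO=\Z$.

The ring $R$ is a product of local principal ideal rings. So each of its ideals is principal, and any two generators of an ideal differ by a unit factor. For $b\in R$ we put
$$
\nu(b)=\#(R/bR)=\#\{x\in R:~bx=0\}.
$$
In $\Z_q$ this is $\gcd(b,q)$. We have $\nu(b)\le\nu(bb')\le\nu(b)\nu(b')$, and $\nu(h)\le\|h\|^k$ for nonzero $h\in\cO$. By the divisor bound, the number of ideals of $R$, the ratio $q/\varphi$ and the quantity
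$$
\varpi=\#\{x\in R^*:~x^2=1\}
$$
are all $q^{o(1)}$.

We use the standard count of points of an ideal lattice. There is $c_F>0$ such that, uniformly over fractional ideals $\fa$ and $t>0$,
\begin{equation}
\label{eq:lattice}
\#\{x\in\fa:~0<\|x\|^k\le t\,\Nm\fa\}=c_Ft+O\left(t^{1-1/k}\right).
\end{equation}
The left hand side vanishes for $t<1$, so it is always $O(t)$. In particular $H\ll\#\fB(H)\ll H$ for $H\ge1$.

\begin{lemma}
\label{lem:Box}
There is $\Delta=q^{o(1)}$ with the following property. For any box $\cI$ of size $M$ there are $u\in R^*$ and $b\in R$ such that
$$
|\e(uh(m-b))-1|\le(\Delta HM/q)^{1/k}\qquad\text{for all } m\in\cI,\ H\ge1,\ h\in\fB(H).
$$
For $F=\Q$ one can take $\Delta=2\pi$.
\end{lemma}

\begin{proof}
Let $\fa$ be the inverse of the product of $\fq$ and the different of $F$. Each $z\in\fa$ defines a character $x\mapsto\exp(2\pi i\,\Tr(zx))$ of $R$. It is primitive exactly when $z\notin\fp\fa$ for all primes $\fp\mid\fq$. By~\eqref{eq:lattice} and inclusion-exclusion, the number of such $z\ne0$ with $\|z\|^k\le t\,\Nm\fa$ is
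$$
c_Ft\varphi/q+O\left(t^{1-1/k}q^{o(1)}\right),
$$
which is positive for some $t=q^{o(1)}$. So there is a primitive character with $\|z\|^k\le q^{-1+o(1)}$. For $F=\Q$ we take $z=1/q$.

This character has the form $x\mapsto\e(u_0x)$ with $u_0\in R^*$. If $\cI=a\fB(M)+b$, we put $u=u_0a^{-1}$ and use $|\e(u_0x)-1|\le2\pi k\|z\|\,\|x\|$ for $x\in\cO$.
\end{proof}

\begin{lemma}
\label{lem:Gauss}
For any character $\chi$ of $R^*$ and any $b\in R$, we have
$$
\Bigl|\sum_{x\in R^*}\chi(x)\,\e(bx)\Bigr|\le(q\nu(b))^{1/2}.
$$
\end{lemma}

\begin{proof}
The absolute value is constant on the orbit $bR^*$, which has at least $\varphi/\nu(b)$ elements. The sum of its squares over all $b\in R$ is $q\varphi$.
\end{proof}

\subsection{Congruences with products}

For the rest of this section we put
\begin{equation}
\label{eq:param}
\eta=\frac\varepsilon4,\qquad s=\left\lceil\frac2\varepsilon\right\rceil,\qquad \sigma=\frac{\eta}{100s},\qquad J=2\left\lceil\frac3\sigma\right\rceil,\qquad\gamma=2^{-J}\sigma,
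\end{equation}
and
$$
H=q^{\varepsilon/2},\qquad\cD=\fB(2^kH)\setminus\{0\}.
$$
Thus $\cD$ contains all nonzero differences of elements of $\fB(H)$, and $H\ll\#\cD\ll H$.

\begin{lemma}
\label{lem:Prod}
The congruence $h_1\cdots h_s\equiv h_{s+1}\cdots h_{2s}\pmod\fq$ has at most $H^{2s}q^{-1+o(1)}$ solutions in $\cD^{2s}$.
\end{lemma}

\begin{proof}
Fix $h_{s+1},\ldots,h_{2s}$. The product $h_1\cdots h_s$ is a nonzero element of $\fB(2^{ks}H^s)$ in a given class modulo $\fq$. Applying~\eqref{eq:lattice} to differences and using $H^s\ge q$, we see that it takes $O(H^s/q)$ values. Each value has $q^{o(1)}$ ideal divisors. By the Dirichlet unit theorem, each ideal has $O((\log 2q)^{k-1})$ generators in $\cD$. So each value has $q^{o(1)}$ factorisations.
\end{proof}

\subsection{A quadratic recurrence}

The next lemma is our substitute for a growth theorem.

\begin{lemma}
\label{lem:Growth}
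Let $q$ be large. Let $u\in R^*$ and $A_0,C_0\in R$ with $\nu(C_0)\le q^\gamma$. For $(h_1,\ldots,h_J)\in\cD^J$ define
\begin{equation}
\label{eq:rec}
A_j=1-uh_jA_{j-1}C_{j-1},\qquad C_j=-uh_jC_{j-1}^2,\qquad j=1,\ldots,J.
\end{equation}
If $\cH\subseteq\cD^J$ and $\#\cH\ge q^{-\gamma}(\#\cD)^J$, then the pair $(A_J,C_J)$ takes at least $q^{2-\eta}$ values on $\cH$.
\end{lemma}

\begin{proof}
\emph{Step 1: common factors with $\fq$.}
We sort the tuples by the ideals $h_j\cO+\fq$, for which there are $q^{o(1)}$ possibilities. This gives ideals $\fd_j\mid\fq$ such that, with
$$
\cD_j=\{h\in\cD:~h\cO+\fq=\fd_j\}\mand\cH'=\cH\cap(\cD_1\times\cdots\times\cD_J),
$$
we have
\begin{equation}
\label{eq:dense}
\#\cH'\ge q^{-2\gamma}(\#\cD)^J,\qquad\text{and hence}\qquad\#\cD_j\ge q^{-2\gamma}\#\cD .
\end{equation}
Let $d_j\in R$ generate $\fd_j/\fq$. By~\eqref{eq:lattice} we have $\#\cD_j\ll H/\Nm\fd_j$, so $\nu(d_j)=\Nm\fd_j\ll q^{2\gamma}$. For each $h\in\cD_j$ we choose a unit $z_j(h)\in R^*$ with
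\begin{equation}
\label{eq:z}
-uh\,z_j(h)=d_j .
\end{equation}
From now on $h_j\in\cD_j$ are independent and uniformly distributed, and $z_j=z_j(h_j)$.

\medskip
\emph{Step 2: a change of variables.}
Put $D_0=C_0$, $x_0=1$ and
$$
D_j=d_jD_{j-1}^2,\qquad x_j=z_jx_{j-1}^2,\qquad\theta_j=A_jx_j .
$$
The elements $D_j$ are not random, and the $x_j$ are units. From~\eqref{eq:rec} and~\eqref{eq:z} we get by induction
$$
C_jx_j=D_j\mand\theta_j=x_j+d_jD_{j-1}\theta_{j-1}.
$$
Therefore
\begin{equation}
\label{eq:theta}
\theta_J=E_0A_0+\sum_{j=1}^JE_jx_j,\qquad\text{where}\quad E_j=\prod_{i=j+1}^Jd_iD_{i-1}.
\end{equation}
We have $E_jD_j=D_J$ and
$$
\nu(D_J)\le\nu(C_0)^{2^J}\prod_{j=1}^J\nu(d_j)^{2^{J-j}}\ll q^{3\cdot2^J\gamma}=q^{3\sigma}.
$$
Hence
\begin{equation}
\label{eq:nuE}
\nu(E_j)\le\nu(D_J)\le q^{\eta/10}.
\end{equation}

We claim that for all $\theta\in R$ and $x\in R^*$,
\begin{equation}
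\label{eq:claim}
\Prob(\theta_J=\theta,\ x_J=x)\le q^{-2+\eta/2}.
\end{equation}
This implies the lemma. Indeed, given $(A_J,C_J)$, the relation $D_Jx_J^{-1}=C_J$ leaves at most $\nu(D_J)$ values for $x_J$, and each of them determines $\theta_J$. So by~\eqref{eq:dense}, \eqref{eq:nuE} and~\eqref{eq:claim}, the pair $(A_J,C_J)$ takes at least $q^{2-\eta/2-\eta/10-2\gamma}\ge q^{2-\eta}$ values on $\cH'$.

\medskip
\emph{Step 3: the distribution of $x_J$.}
For a character $\chi$ of $R^*$, let $\zeta_j(\chi)=\E\,\chi(z_j)$. By~\eqref{eq:z}, if two products of $s$ values $z_j(h)$ are equal, then the corresponding products of the elements $h$ are congruent modulo $\fq$. Thus orthogonality, Lemma~\ref{lem:Prod} and~\eqref{eq:dense} give
\begin{equation}
\label{eq:moment}
\sum_\chi|\zeta_j(\chi)|^{2s}\le\frac{\varphi\, H^{2s}q^{-1+o(1)}}{(\#\cD_j)^{2s}}\le q^{4s\gamma+o(1)}\le q^{s\sigma}.
\end{equation}
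We have $x_J=\prod_jz_j^{2^{J-j}}$, and the map $\chi\mapsto\chi^{2^{J-j}}$ is at most $\varpi^J$-to-one. Since $J\ge2s$ and $|\zeta_j|\le1$, the H\"older inequality and~\eqref{eq:moment} yield
\begin{equation}
\label{eq:xJ}
\Prob(x_J=x)\le\frac1\varphi\sum_\chi\prod_{j=1}^{2s}\left|\zeta_j\bigl(\chi^{2^{J-j}}\bigr)\right|\le\frac{\varpi^Jq^{s\sigma}}\varphi=q^{-1+\eta/100+o(1)}.
\end{equation}
It also follows from~\eqref{eq:moment} that
\begin{equation}
\label{eq:X}
\cX_j=\{\chi:~|\zeta_j(\chi)|\ge q^{-\sigma}\}\qquad\text{satisfies}\qquad\#\cX_j\le q^{3s\sigma}=q^{3\eta/100}.
\end{equation}

\medskip
\emph{Step 4: the joint distribution.}
For $\xi\in R$ and $0\le j\le J$ define a function on $R^*$ by
$$
f_{j,\xi}(x)=\E\Bigl[\e\Bigl(\xi\sum_{i=1}^jE_ix_i\Bigr)\mathbf 1_{x_j=x}\Bigr].
$$
By~\eqref{eq:theta},
\begin{equation}
\label{eq:Fourier}
\Prob(\theta_J=\theta,\ x_J=x)\le\frac1q\sum_{\xi\in R}|f_{J,\xi}(x)| .
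\end{equation}
An element $\xi$ with $\nu(\xi)>q^{1-\eta/4}$ lies in an ideal with fewer than $q^{\eta/4}$ elements, so there are at most $q^{\eta/4+o(1)}$ such $\xi$. By~\eqref{eq:xJ} they contribute at most $q^{-2+\eta/3}$ to~\eqref{eq:Fourier}. To prove~\eqref{eq:claim}, it now suffices to show that
\begin{equation}
\label{eq:minor}
|f_{J,\xi}(x)|\le q^{-2}\qquad\text{if}\quad\nu(\xi)\le q^{1-\eta/4}.
\end{equation}

Fix such a $\xi$. By independence, $f_{j,\xi}=M_jT_jSf_{j-1,\xi}$, where the operators on $\ell^2(R^*)$ are given by
$$
(Sf)(x)=\sum_{y^2=x}f(y),\qquad(T_jf)(x)=\E f\bigl(xz_j^{-1}\bigr),\qquad(M_jf)(x)=\e(\xi E_jx)f(x).
$$
Here $\|S\|\le\varpi^{1/2}$ and $M_j$ is unitary. The operator $T_j$ is diagonal in the orthonormal basis $\{\varphi^{-1/2}\chi\}$, with eigenvalues $\overline{\zeta_j(\chi)}$. Let $P_j$ be the orthogonal projection onto the span of $\cX_j$. Then $\|T_j\|\le1$ and $\|T_j(1-P_j)\|\le q^{-\sigma}$, so
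$$
\|T_{j+1}SM_jT_j\|\le2\varpi^{1/2}q^{-\sigma}+\|P_{j+1}SM_jP_j\| .
$$
The matrix entries of the last operator are the Gauss sums
$$
\frac1\varphi\sum_{y\in R^*}\chi(y)\,\overline{\chi'}(y^2)\,\e(\xi E_jy),\qquad\chi\in\cX_j,\ \chi'\in\cX_{j+1}.
$$
By~\eqref{eq:nuE} we have $\nu(\xi E_j)\le q^{1-3\eta/20}$, so Lemma~\ref{lem:Gauss} bounds each entry by $q^{-3\eta/40+o(1)}$. Together with~\eqref{eq:X} this gives
$$
\|P_{j+1}SM_jP_j\|\le q^{3\eta/100-3\eta/40+o(1)}\le q^{-\sigma}.
$$
Hence
$$
\|f_{j+1,\xi}\|_2\le q^{-\sigma+o(1)}\|f_{j-1,\xi}\|_2,\qquad j=1,\ldots,J-1.
$$
Since $\|f_{0,\xi}\|_2=1$ and $\sigma J/2\ge3$, we obtain $\|f_{J,\xi}\|_2\le q^{-3+o(1)}$, which proves~\eqref{eq:minor}.
\end{proof}

\subsection{Matrix coefficients}

Let $\pi$ be a unitary representation of $G=\SL_2(R)$ on a finite dimensional space $V$, and put
$$
U(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad b\in R.
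$$
The space $V$ is the orthogonal sum of the subspaces
$$
V_m=\{v\in V:~\pi(U(b))v=\e(mb)v\ \text{ for all } b\in R\},\qquad m\in R.
$$
We write $v_m$ for the component of $v$ in $V_m$.

\begin{lemma}
\label{lem:Mean}
If $\|v\|=1$ and $v_m=0$ for all $m\notin R^*$, then
$$
\sum_{g\in G}|\langle\pi(g)v,v\rangle|^2\le q^{2+o(1)}.
$$
\end{lemma}

\begin{proof}
For $t\in R^*$ let $Y(t)=\mathrm{diag}(t,t^{-1})$. Then $\pi(Y(t))$ maps $V_m$ to $V_{mt^{-2}}$. So for any unit vector $y$,
\begin{align*}
\E_{t\in R^*}\E_{b\in R}|\langle\pi(Y(t)U(b))v,y\rangle|^2
&=\sum_{m\in R^*}\E_{t\in R^*}|\langle\pi(Y(t))v_m,y\rangle|^2\\
&\le\sum_{m\in R^*}\|v_m\|^2\,\E_{t\in R^*}\|y_{mt^{-2}}\|^2\le\frac\varpi\varphi .
\end{align*}
In the sum over $G$ we replace $g$ by $gY(t)U(b)$, average over $t$ and $b$, and apply this bound with $y=\pi(g)^{-1}v$. Since $\#G\le q^3$, the result follows.
\end{proof}

\begin{lemma}
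\label{lem:Coeff}
With the parameters~\eqref{eq:param}, put $\delta_0=\gamma/(2k\cdot3^J)$, and let $q$ be large. Let $\cI$ be a box of size at most $q^{1-\varepsilon}$, and let $v$ be a unit vector with $v_m=0$ for all $m\notin\cI\cap R^*$. Then
$$
|\langle\pi(g)v,v\rangle|<q^{-\delta_0}
$$
for every $g\in G$ whose lower left entry $C$ satisfies $\nu(C)\le q^{\delta_0}$.
\end{lemma}

\begin{proof}
Write $c(g)=\langle\pi(g)v,v\rangle$ and $\lambda_j=q^{-3^j\delta_0}$ for $0\le j\le J$. Thus $\lambda_{j+1}=\lambda_j^3$ and $\lambda_J=q^{-\gamma/2k}$. Take $u$ and $b$ from Lemma~\ref{lem:Box}. Then
\begin{equation}
\label{eq:invar}
\|\e(-uhb)\pi(U(uh))v-v\|\le q^{-\varepsilon/2k+o(1)}\le\lambda_J/2,\qquad h\in\fB(H).
\end{equation}

We first show that if $0\le j<J$ and $|c(g)|\ge\lambda_j$, then
\begin{equation}
\label{eq:step}
\#\left\{h\in\cD:~\bigl|c\bigl(gU(uh)g^{-1}\bigr)\bigr|\ge\lambda_{j+1}\right\}\ge\lambda_{j+1}\#\cD .
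\end{equation}
Let $y=\pi(g)^{-1}v$ and
$$
P=\E_{h\in\fB(H)}\e(-uhb)\pi(U(uh)).
$$
We have $|\langle v,y\rangle|\ge\lambda_j$, so~\eqref{eq:invar} gives $\|P^*y\|\ge|\langle Pv,y\rangle|\ge\lambda_j/2$. Expanding the square, we obtain
$$
\frac{\lambda_j^2}4\le\E_{h,h'\in\fB(H)}\bigl|\langle\pi(U(u(h-h')))y,y\rangle\bigr|
\le\frac1{\#\fB(H)}\Bigl(1+\sum_{h\in\cD}\bigl|c\bigl(gU(uh)g^{-1}\bigr)\bigr|\Bigr).
$$
If~\eqref{eq:step} failed, the last sum would be at most $2\lambda_j^3\#\cD$. We would then have $\lambda_j^2\ll H^{-1}+\lambda_j^3$, which is false for large $q$.

Now assume that $|c(g_0)|\ge\lambda_0$ for some $g_0\in G$ with first column $(A_0,C_0)$, where $\nu(C_0)\le q^{\delta_0}$. For $(h_1,\ldots,h_J)\in\cD^J$ put
$$
g_j=g_{j-1}U(uh_j)g_{j-1}^{-1},\qquad j=1,\ldots,J.
$$
For a matrix $g\in G$ with first column $(A,C)$ we have
$$
gU(x)g^{-1}=\begin{pmatrix}1-xAC&xA^2\\-xC^2&1+xAC\end{pmatrix}.
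$$
So the first columns $(A_j,C_j)$ of the matrices $g_j$ satisfy~\eqref{eq:rec}.

Applying~\eqref{eq:step} repeatedly, we see that the set $\cH$ of tuples with $|c(g_J)|\ge\lambda_J$ satisfies
$$
\#\cH\ge\lambda_1\cdots\lambda_J(\#\cD)^J\ge\lambda_J^2(\#\cD)^J\ge q^{-\gamma}(\#\cD)^J .
$$
By Lemma~\ref{lem:Growth}, there are at least $q^{2-\eta}$ matrices $g$ with pairwise distinct first columns and $|c(g)|\ge\lambda_J$.

Right multiplication by $U(uh)$ does not change the first column. The elements of $\fB(H)$ are distinct modulo $\fq$, since their nonzero differences have norm at most $2^kH<q$ in absolute value. Hence the products $gU(uh)$, $h\in\fB(H)$, are all distinct. By~\eqref{eq:invar} they satisfy $|c(gU(uh))|\ge\lambda_J/2$. Therefore
$$
\sum_{g\in G}|c(g)|^2\gg q^{2-\eta}H\lambda_J^2\ge q^{2+\varepsilon/4-\gamma},
$$
which contradicts Lemma~\ref{lem:Mean}.
\end{proof}

\section{Proofs}

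\subsection{Proof of Theorems~\ref{thm:Z} and~\ref{thm:F}}

A progression of length $M$ is contained in a box of size $M$ for $F=\Q$, so we treat both theorems together. We may assume that $q$ is large, that $\cA$ is supported on $\cI\cap R^*$, and that $\|\cA\|_2=1$.

Let $V$ be the space of functions $f$ on the row vectors $(x,y)\in R^2$ with $xR+yR=R$ which satisfy $f(tx,ty)=\overline\psi(t)f(x,y)$ for all $t\in R^*$. We give it the norm $\|f\|^2=\varphi^{-1}\sum|f(x,y)|^2$. The group $G$ acts unitarily by $(\pi(g)f)(x,y)=f((x,y)g)$. For $m\in R$ put
$$
f_m(x,y)=\begin{cases}q^{-1/2}\,\overline\psi(x)\,\e\left(myx^{-1}\right)&\text{if } x\in R^*,\\0&\text{otherwise.}\end{cases}
$$
Then $f_m\in V_m$ and $\|f_m\|=1$. For $W=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ we have $(x,y)W=(-y,x)$, and so
$$
\langle\pi(W)f_m,f_n\rangle=\frac1q\sum_{y\in R^*}\overline\psi(-y)\,\e\left(-my^{-1}-ny\right)=\frac1q\,\cK_{\fq,\psi}(m,n).
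$$
Let $v=\sum_m\alpha_mf_m$ and $w=\pi(W)v$, which are unit vectors. The bilinear form equals $q\sum_{n\in\cJ}\beta_n\langle w,f_n\rangle$. By the Cauchy inequality it is enough to prove that
\begin{equation}
\label{eq:goal}
\sum_{n\in\cJ}|\langle w,f_n\rangle|^2\ll\frac1L,\qquad\text{where}\quad L=2^{-k}\min\left\{\frac q{\Delta N},\,q^{\delta_0}\right\}
\end{equation}
and $\Delta$ is as in Lemma~\ref{lem:Box}.

For $L<1$ this is the Bessel inequality, so let $L\ge1$. Apply Lemma~\ref{lem:Box} to $\cJ$ and put
$$
w'=\E_{h\in\fB(L)}\e(-uhb)\pi(U(uh))w .
$$
For $n\in\cJ$ we have $\langle w',f_n\rangle=\langle w,f_n\rangle\,\E_{h\in\fB(L)}\e(uh(n-b))$, and the last average is within $1/2$ of $1$. Hence, by the Bessel inequality,
$$
\sum_{n\in\cJ}|\langle w,f_n\rangle|^2\le4\|w'\|^2\le\frac4{\#\fB(L)}+4\max_{0\ne h\in\fB(2^kL)}\bigl|\bigl\langle\pi\bigl(W^{-1}U(uh)W\bigr)v,v\bigr\rangle\bigr| .
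$$
The lower left entry of $W^{-1}U(uh)W$ is $-uh$, and $\nu(uh)\le2^kL\le q^{\delta_0}$. By Lemma~\ref{lem:Coeff} the maximum is at most $q^{-\delta_0}\le1/L$, and~\eqref{eq:goal} follows.

Thus the bilinear form is
$$
O\left(\|\cB\|_2\left((\Delta Nq)^{1/2}+q^{1-\delta_0/2}\right)\right).
$$
Finally, $J=O(\varepsilon^{-2})$ with an absolute constant, so $\delta_0/2\ge k^{-1}\exp(-C\varepsilon^{-2})$. \qed

\subsection{Proof of Theorem~\ref{thm:Gauss}}

For primitive $\chi$ we have $\cG_q(\chi,m)=\overline\chi(m)\cG_q(\chi,1)$, so only units $m$ contribute. For $b\in\Z_q^*$ put
\begin{equation}
\label{eq:omega}
\omega(b)=\sum_{\chi\in\Omega_q^*}\chi(b)=\sum_{d\mid\gcd(b-1,q)}\mu(q/d)\varphi(d),
\end{equation}
see~\cite[Chapter~3]{IwKow}. For each $d\mid q$ there are $\varphi(q)/\varphi(d)$ units $b\equiv1\pmod d$, so $\sum_b|\omega(b)|\le q^{1+o(1)}$. We open both Gauss sums and collect the terms by the product $b$ of the two summation variables. This gives
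$$
\cT_q(\cA,\cB)=\sum_{b\in\Z_q^*}\omega(b)\sum_{m\in\cI}\sum_{n\in\cJ}\alpha_m\beta_n\cK_q(m,bn).
$$
Each set $b\cJ$ is a progression of length $N$, so Theorem~\ref{thm:Z} applies to every inner sum. The result follows after decreasing $\delta$. \qed

\subsection{Proof of Theorem~\ref{thm:Moment}}

We may assume that $\alpha_m=0$ when $\gcd(m,q)>1$ and that $\|\cA\|_2=1$. We use $\#\Omega_q^*=q^{1+o(1)}$ and Deligne's bound $|\lambda_f(n)|\le n^{o(1)}$.

Let $\kappa$ be the weight of $f$. By the approximate functional equation~\cite[Theorem~5.3 and Proposition~5.4]{IwKow}, for $\chi\in\Omega_q^*$ we have
\begin{align*}
L(f\otimes\chi,1/2)&=\sum_{n\ge1}\frac{\lambda_f(n)\chi(n)}{n^{1/2}}\,\Psi\left(\frac n{q^{1+\varepsilon/2}}\right)\\
&\qquad+i^\kappa\frac{\cG_q(\chi,1)^2}q\sum_{n\ge1}\frac{\lambda_f(n)\overline\chi(n)}{n^{1/2}}\,\Psi\left(\frac n{q^{1-\varepsilon/2}}\right).
\end{align*}
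Here $\Psi$ depends only on $f$ and satisfies $\Psi(y)=1+O(y)$ and $\Psi(y)\ll_A(1+y)^{-A}$ for every $A>0$. With a negligible error we cut off the first sum at $Z=q^{1+2\varepsilon/3}$ and the second at $q^{1-\varepsilon/3}$.

The second sum contributes $i^\kappa\cT_q(\cA,\cB)/(q\,\#\Omega_q^*)$ to $\fM_f(q;\cA)$, where
$$
\beta_n=\lambda_f(n)n^{-1/2}\Psi\left(nq^{-1+\varepsilon/2}\right).
$$
Since $\|\cB\|_2\le q^{o(1)}$, Theorem~\ref{thm:Gauss} with $\varepsilon/3$ in place of $\varepsilon$ shows that this is $O(q^{-\delta})$ for some $\delta>0$.

In the first sum we average over $\chi$ using~\eqref{eq:omega}. The terms $n=m$ give the main term, with an error of at most $Mq^{-1+o(1)}$. The other terms contribute at most
$$
q^{-1+o(1)}\sum_{d\mid q}d\sum_{m\le M}|\alpha_m|\sum_{\substack{n\le Z,\ n\ne m\\ n\equiv m\ (\mathrm{mod}\ d)}}n^{-1/2}.
$$
The part of the inner sum with $n>d$ is $O(Z^{1/2}/d)$, which leads to $(MZ)^{1/2}q^{-1+o(1)}\le q^{-\varepsilon/6+o(1)}$. A term with $n\le d$ occurs only if $d<M$, and then $n$ is the least positive residue of $m$ modulo $d$. By the Cauchy inequality, these terms give at most
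$$
q^{-1+o(1)}\sum_{d\mid q,\ d<M}d\,(M/d)^{1/2}\le Mq^{-1+o(1)}\le q^{-\varepsilon+o(1)}.
$$
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:Sieve}}

We first remove the coprimality condition for initial intervals. We claim that there is $\delta_1>0$, depending only on $\varepsilon$, such that for arbitrary weights and $N\le c^{1-\varepsilon}$,
\begin{equation}
\label{eq:nocop}
\sum_{m=1}^N\sum_{n=1}^N\alpha_m\beta_n\cK_c(m,n)\ll\|\cA\|_2\|\cB\|_2\,c^{1-\delta_1}.
\end{equation}

Fix $d=\gcd(m,c)\le N$ and put $r=c/d\ge c^\varepsilon$. Write $d=d_1d_2$, where $d_2$ is the largest divisor of $c$ which is coprime to $r$. Every prime factor of $d_1$ divides $r$. So the Chinese remainder theorem, followed by summation over residue classes modulo $r$, gives
$$
\cK_c(m,n)=d_1\,\cK_{d_2}(0,n)\,\cK_r\left(m/d,\ d_2^{-1}(n/d_1)\right)
$$
if $d_1\mid n$, and $\cK_c(m,n)=0$ otherwise. We also fix $e=\gcd(n,d_2)$, so that the Ramanujan sum satisfies $|\cK_{d_2}(0,n)|\le e$.

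The integer $m/d$ is coprime to $r$ and is at most $N/d\le r^{1-\varepsilon}$. The range of $n/(d_1e)$ is covered by $O(d_2/e)$ disjoint intervals of length $\lfloor N/d\rfloor$, and $ed_2^{-1}$ is a unit modulo $r$. We apply Theorem~\ref{thm:Z} modulo $r$, with $\delta\le\varepsilon/2$, to each interval and then use the Cauchy inequality. The pair $(d,e)$ thus contributes at most a constant times $\|\cA\|_2\|\cB\|_2$ times
$$
d_1e\,(d_2/e)^{1/2}r^{1-\delta}\le dr^{1-\delta}\le c^{1-\varepsilon\delta}.
$$
There are $c^{o(1)}$ such pairs, so~\eqref{eq:nocop} follows.

We now use a known consequence of the Kuznetsov formula and the large sieve for the regular spectrum, see~\cite[Section~8]{DeIw} and~\cite[Section~3]{Pas1}. Let $\Phi\ge0$ be a fixed nonzero smooth function with compact support in $(0,\infty)$, and write $\|a\|^2=\sum|a_n|^2$. For $N\le q$ and $1\le X\le q^2$, the left hand side in Theorem~\ref{thm:Sieve} is
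$$
\ll\Biggl|\sum_{c\equiv0\ (\mathrm{mod}\ q)}\frac1c\sum_{N<m,n\le2N}\overline{a_m}\,a_n\cK_c(m,n)\,\Phi\left(\frac{X\sqrt{mn}}c\right)\Biggr|+q^{o(1)}\|a\|^2 .
$$
Only $O(NX/q)$ moduli $c$ occur, and for large $q$ they all satisfy $2N\le c^{1-\varepsilon/2}$. We separate $m$ and $n$ by Mellin inversion of $\Phi$ and apply~\eqref{eq:nocop} with $\varepsilon/2$ in place of $\varepsilon$. The sum over $c$ is then $O\left(NXq^{-1-\delta_1}\|a\|^2\right)$, and the theorem follows with $\delta=\delta_1$. \qed

\section{Comments and further applications}

Our exponent is very small, since each step of the iteration costs a power of the size of the matrix coefficient. At $M=N=q^{1/2}$, Theorem~\ref{thm:Z} gives a short new proof of a power saving for all moduli, but the saving $q^{-1/32}$ of~\cite{BlPa} is much larger. We have not been able to make $\delta$ proportional to $\varepsilon$ while keeping the uniformity in the progressions.

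Lemma~\ref{lem:Coeff} concerns an arbitrary unitary representation of $\SL_2(\cO/\fq)$, and we have used it for only one family of them. It may therefore be useful for other complete sums which are matrix coefficients of this group.

The argument needs both variables to lie in progressions or boxes, so it does not cover the arbitrary supports allowed in~\cite{Shp}. It also needs the conjugates $gUg^{-1}$ to stay in a family of bounded dimension. We do not see such a family for hyper-Kloosterman sums of rank at least three.

\end{document}
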